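\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, hyperref}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\begin{document}
\title{Chen's theorem with restricted digits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Fix a large base $q$ and a digit $a_0$. We show that there are infinitely many primes $p$ such that $p+2$ has at most two prime factors and neither $p$ nor $p+2$ contains the digit $a_0$. If $a_0\ne 1$, we show that every large even integer is the sum of a prime and a product of at most two primes, with both summands avoiding $a_0$. Subject to local conditions, an arbitrary set of $cq$ digits can be excluded, where $c>0$ is an absolute constant.
\end{abstract}
\maketitle

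\section{Introduction}
Given a base $q$ and a set of digits $\mathcal{E}\subseteq\{0,\dots,q-1\}$, write
\[\mathcal{A}=\{n\ge 1:\text{no digit of $n$ in base $q$ lies in $\mathcal{E}$}\}.\]
Leading zeros are not counted, and we call the digits outside $\mathcal{E}$ \emph{permitted}. As soon as one digit is excluded, the proportion of the integers up to $x$ which lie in $\mathcal{A}$ decays like a power of $x$. A theorem about primes therefore says nothing in itself about primes in $\mathcal{A}$. We are concerned here with Chen's theorems \cite{Chen} that every large even integer has the form $p+P_2$, and that $p+2=P_2$ infinitely often. As usual $p$ is a prime and $P_2$ is a product of at most two primes.

Dartyge and Mauduit \cite{DM} found almost primes with missing digits. Maynard \cite{MayLarge} obtained an asymptotic formula for the primes in $\mathcal{A}$ when $q$ is large and $\#\mathcal{E}<q^{1/5-\epsilon}$. In \cite{MayTen} he found primes missing one decimal digit, and primes missing up to $q^{23/80}$ arbitrary digits in a large base. For one excluded digit in a large base, Leng and Sawhney \cite{LS} proved the three primes theorem with all summands in $\mathcal{A}$.

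The closest work to ours is that of Nath \cite{Nath}, again for one excluded digit in a large base. He showed that the primes in $\mathcal{A}$ have level of distribution $1/3-\epsilon$, or $1/2-\epsilon$ with well-factorable weights, and deduced that infinitely many of them have the form $1+m^2+n^2$ when $q$ is odd. Chen's argument also requires weights which are not well-factorable, and information about products of three primes. Matom\"aki and Shao \cite{MS} carried it out in Bohr sets of bounded rank and fixed radius, which have positive density.

We prove both of Chen's theorems with the prime and the almost prime lying in $\mathcal{A}$. Throughout, $q_0$ is a sufficiently large absolute constant.

\begin{thrm}\label{thrm:Goldbach}
Let $q\ge q_0$ and $\mathcal{E}=\{a_0\}$ with $a_0\ne 1$. Then every sufficiently large even integer $N$ can be written as
\[N=p+P_2,\qquad p\in\mathcal{A},\quad P_2\in\mathcal{A}.\]
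If $a_0=1$, the same is true without the requirement $P_2\in\mathcal{A}$.
\end{thrm}

The digit $1$ is a genuine exception. If $N=2q^j-2$ is a sum of two positive integers, then either the larger one begins with a $1$, or both are equal to the composite number $q^j-1$. There is no such obstruction in the twin problem.

\begin{thrm}\label{thrm:Twin}
Let $q\ge q_0$ and $\mathcal{E}=\{a_0\}$. Then for all sufficiently large $x$ we have
\begin{equation}\label{eq:Twin}
\#\{p\le x:\ p\in\mathcal{A},\ p+2\in\mathcal{A},\ p+2=P_2\}\gg_q\frac{\#(\mathcal{A}\cap[1,x])}{(\log{x})^2}.
\end{equation}
\end{thrm}

The right hand side has the order of magnitude which one expects for the number of twin primes in $\mathcal{A}$. The almost primes that we produce have no prime factor below $x^{1/8}$ (or $N^{1/8}$ in Theorem \ref{thrm:Goldbach}).

Our main result is that a positive proportion of the digits may be excluded, and that these digits need have no structure.

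\begin{thrm}\label{thrm:Many}
There is an absolute constant $c>0$ such that the following holds whenever $q\ge q_0$ and $\#\mathcal{E}\le cq$.
\begin{enumerate}
\item If there are permitted digits $r$ and $r+2$ which are both coprime to $q$, then \eqref{eq:Twin} holds for all sufficiently large $x$.
\item Suppose that each of $0,\dots,q-1$ is a sum of two numbers, each of which is zero or a permitted digit. Let $N$ be a sufficiently large even integer which is congruent modulo $q$ to a sum of two permitted digits coprime to $q$. Then $N$ has at least $N^{1-2/\log{q}}$ representations $N=p+P_2$ with $p,P_2\in\mathcal{A}$.
\end{enumerate}
\end{thrm}

For even $a$ there are $\gg q/(\log\log{q})^2$ residues $r$ modulo $q$ with $(r(r-a),q)=1$. The coprimality hypotheses are therefore automatic if $\#\mathcal{E}$ is at most a small multiple of $q/(\log\log{q})^2$.

Theorem \ref{thrm:Many} also has a consequence in small bases. Any occurrence of a given string of $2j$ digits in base $g$ contains a complete digit in base $g^j$, for which there are at most $j+1$ possibilities. Hence, if $j$ is a large absolute constant, then for every $g\ge 2$ and every such string there are infinitely many primes $p$ with $p+2=P_2$ such that the string occurs in neither $p$ nor $p+2$.

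We have not computed $q_0$ or $c$, and the method is far from treating a single missing digit in base $10$. The thresholds for $N$ and $x$ are ineffective because we use the Siegel--Walfisz theorem.

\section{Notation}
We write $e(t)=e^{2\pi i t}$, and $\|t\|$ for the distance from $t$ to $\mathbb{Z}$. The divisor function is $\tau$, Euler's function is $\phi$, and $\mathbf{1}_{\mathbb{P}}$ is the indicator function of the primes. By $n\sim N$ we mean $N\le n<2N$. For a finitely supported function or measure $G$ on $\mathbb{Z}$ we put $\hat{G}(\theta)=\sum_n G(n)e(n\theta)$.

An absolute constant $\epsilon\in(0,1/100)$ is chosen in Lemma \ref{lmm:Progression}, by a numerical condition involving no other parameter. We set
\[\delta=\frac{\epsilon}{32},\qquad \kappa=\frac{\delta}{48},\qquad \eta=4^{-1/\kappa},\]
and take $q_0$ large in terms of these. The base $q\ge q_0$ is fixed and implied constants may depend on it. The integer $k$ tends to infinity, and
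\[X=q^k,\quad Y=q^3X,\quad L=\log{Y},\quad D=Y^{1/2-\epsilon},\quad y=Y^{1/3-\epsilon},\quad z=Y^{1/8}.\]
Finally, we define
\[\mathcal{Q}(\theta)=\min_{r\ge 1}\max(r,Y\|r\theta\|),\qquad \mathfrak{M}(Q)=\{\theta\in\mathbb{R}/\mathbb{Z}:\mathcal{Q}(\theta)\le Q\}.\]
Dirichlet's theorem gives $1\le\mathcal{Q}(\theta)\le Y^{1/2}$. Each $\theta\in\mathfrak{M}(Q)$ has the form
\begin{equation}\label{eq:Arc}
\theta=\ell/r+\beta,\qquad (\ell,r)=1,\quad r\le Q,\quad |\beta|\le Q/X.
\end{equation}

\section{Outline}
Once the carries in the addition $n+m=N$ are fixed, the condition $n,m\in\mathcal{A}$ restricts each digit of $n$ separately. Both problems thus reduce to finding primes $n$, with a linear function of $n$ almost prime, in a product set $\mathcal{B}$ of digit strings. Chen's sieve supplies a minorant $g$ for this property. The classical argument shows that $g$ has positive mean on any suitable progression whose modulus is a power of $\log{X}$ and whose length is within a power of $\log{X}$ of $X$. Such a progression is what remains on fixing the first and last $O(\log\log{X})$ digits. Our task is to show that restricting all the other digits hardly changes the mean of $g$.

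The only further information we use about $g$ is that it is a linear combination of non-negative functions whose Fourier transforms save a factor $\mathcal{Q}(\theta)^\delta$. This comes from the factorization of the moduli in the linear sieve, and is proved in Section \ref{sec:Exponential}.

In \cite{MayLarge} a saving of this kind is played against the $L^1$ norm of the Fourier transform of the digit set on $\mathfrak{M}(Q)$, which loses only a small power of $Q$ when few digits are excluded. For a typical set of $cq$ excluded digits the loss is of order $q^{1/2}$ for each digit position, and this is much more than we save. We get round this by a second sieve, in which the positions of the digits play the part of the primes. Truncated inclusion--exclusion gives upper and lower bounds for $\mathbf{1}_{\mathcal{B}}$ in which each term involves the excluded digits at only a small proportion of the positions. The loss is then a small power again.

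A single truncation would control the $L^1$ norm on the whole circle, but not on $\mathfrak{M}(Q)$ for small $Q$. The latter is governed by the $O(\log{Q})$ digits at the two ends of the expansion. We therefore group the positions dyadically by their distance from the nearer end, and truncate in each group. The inequality which combines the groups is that of the Brun--Hooley sieve \cite{FH}. Truncated inclusion--exclusion is also the standard way to show that limited independence suffices to estimate the probability of a product set \cite{EGLNV}. We arrive at a transference principle, Proposition \ref{prpstn:Transfer}, which makes no reference to primes.

\section{Exponential sums in arithmetic progressions}\label{sec:Exponential}
The estimates of this section are variants of those of Mikawa \cite{Mikawa} and Matom\"aki \cite{Matomaki}; see also \cite{MS,Nath}. We include proofs in the form that we need. Put
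\[W=\mathcal{Q}(\theta)^{2\epsilon}\le\min(\mathcal{Q}(\theta),Y^\epsilon).\]

\begin{lmm}\label{lmm:Linear}
For $1\le T\ll Y$ we have
\[\sum_{t\le T}\tau(t)\min\Bigl(\frac{Y}{t},\frac{1}{\|t\theta\|}\Bigr)\ll YL^{3}\Bigl(\frac{1}{\mathcal{Q}(\theta)}+\frac{T}{Y}\Bigr)^{1/2}.\]
\end{lmm}
\begin{proof}
Let $Q=\mathcal{Q}(\theta)$. There are coprime $\ell,r$ with $r\le 2Y/Q$ and $|r\theta-\ell|\le Q/(2Y)\le 1/r$, and the definition of $\mathcal{Q}$ forces $r\ge Q$. By Vinogradov's lemma \cite[Lemma 2.2]{Vaughan}, the sum without the factor $\tau(t)$ is
\[\ll (Y/r+T+r)L\ll (Y/Q+T)L.\]
We conclude by Cauchy's inequality, since $\sum_{t\le T}\tau(t)^2Y/t\ll YL^4$.
\end{proof}

\begin{lmm}\label{lmm:Quadratic}
For $U\ge 1$ and $T\ll Y^{1-\epsilon}$ we have
\[\sum_{u\sim U}\sum_{s\le T/u^2}\tau(s)^2\min\Bigl(\frac{Y}{u^2s},\frac{1}{\|u^2s\theta\|}\Bigr)\ll \frac{YL^{O(1)}}{UW^{1/32}}.\]
\end{lmm}
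\begin{proof}
Restrict to $s\sim S$, and put $H=Y/(U^2S)$, so that $H\gg Y^\epsilon\ge W$. Since $\sum_{u\sim U}\sum_{s\sim S}\tau(s)^4H\ll YL^{O(1)}/U$, Cauchy's inequality reduces us to proving that
\[\Sigma:=\sum_{u\sim U}\sum_{s\sim S}\min\bigl(H,\|u^2s\theta\|^{-1}\bigr)\ll\frac{YL^{O(1)}}{UW^{1/16}}.\]
If $U\le W^{1/4}$ we put $t=u^2s\le 8Y/H$. Lemma \ref{lmm:Linear} then gives $\Sigma\ll YL^3W^{-1/2}$, which suffices.

Suppose that $U>W^{1/4}$. For real numbers $t_i$ and $1\le H'\le H$, majorizing by a Fej\'er kernel gives $H'\#\{i:\|t_i\|\le 1/H'\}\ll\sum_{0\le h\le H}|\sum_ie(ht_i)|$. We sum this over dyadic $H'$ and put $t=hs$, obtaining
\[\Sigma\ll LUS+L\Sigma',\qquad \Sigma'=\sum_{t\le 2Y/U^2}\tau(t)\Bigl|\sum_{u\sim U}e(tu^2\theta)\Bigr|.\]
Here $US=Y/(UH)$ is acceptable. By Cauchy's inequality and Weyl differencing,
\[(\Sigma')^2\ll\frac{YL^3}{U^2}\sum_{t\le 2Y/U^2}\Bigl(U+\sum_{1\le v\le U}\min\bigl(U,\|2tv\theta\|^{-1}\bigr)\Bigr).\]
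We have $2tv\le 4Y/U$, and so $U\ll Y/(2tv)$. Lemma \ref{lmm:Linear} now shows that
\[(\Sigma')^2\ll \frac{Y^2L^6}{U^2}\Bigl(\frac{1}{\mathcal{Q}(\theta)}+\frac{1}{U}\Bigr)^{1/2}\ll\frac{Y^2L^6}{U^2W^{1/8}}.\qedhere\]
\end{proof}

We call a positive integer $d$ \emph{factorable} if, for every $R\in[y,D]$, it can be written as $d=d_1d_2$ with $d_1\le R$ and $d_2\le D/R$. In particular $d\le D$. Let $0<|a|\le 2Y$, let $\mathcal{H}\subseteq(X,Y]$ be an interval, and let $|c_d|\le 1$ be coefficients supported on factorable $d$ coprime to $a$. We write
\[S_f(\theta)=\sum_dc_d\sum_{\substack{n\in\mathcal{H}\\ n\equiv a\Mod{d}}}f(n)e(n\theta).\]
The next two lemmas are uniform in $a$, $\mathcal{H}$ and the $c_d$.

\begin{lmm}[Bilinear sums]\label{lmm:TypeII}
Let $\alpha,\beta$ be sequences bounded by $1$ and supported on integers of size at least $Y^{1/3}/q^3$. Then $S_{\alpha*\beta}(\theta)\ll YL^{O(1)}\mathcal{Q}(\theta)^{-\delta}$.
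\end{lmm}
\begin{proof}
We may suppose that $\alpha_m$ and $\beta_n$ are supported on $m\sim M$ and $n\sim N$, where $MN\asymp Y$ and, by symmetry, $Y^{1/3}\ll N\le M$. Choose $R\in[y,D]$ with $R\asymp NY^{-\epsilon}$, and fix a corresponding factorization $d=d_1d_2$ of each modulus. We may also suppose that $d_1\sim U$, where $U\le R$.

We apply Cauchy's inequality in the variables $d_1$ and $m$. This gives
\[|S_{\alpha*\beta}(\theta)|^2\ll UM\sum_{d_1\sim U}\sum_{d_2,d_2'}\sum_{n,n'\sim N}\Bigl|\sum_m e\bigl(m(n-n')\theta\bigr)\Bigr|,\]
where $d_2,d_2'\le D/R$ and $(d_1d_2d_2',a)=1$. The variable $m$ runs over a subinterval of $[M,2M)$, subject to
\[mn\equiv a\Mod{d_1d_2},\qquad mn'\equiv a\Mod{d_1d_2'}.\]
Let $h=(d_2,d_2')$. If these congruences are soluble then $n-n'=d_1hj$ for an integer $j$, and $m$ lies in a single class modulo $v=d_1d_2d_2'/h$. Note that
\[v\le d_1d_2d_2'\le D^2/R\ll MY^{-\epsilon}.\]
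The sum over $m$ is therefore $\ll\min(M/v,\|v(n-n')\theta\|^{-1})$.

The terms with $j=0$ contribute
\[\ll UM\cdot MN\sum_{d_1\sim U}\sum_{d_2,d_2'\le D}\frac{(d_2,d_2')}{d_1d_2d_2'}\ll \frac{Y^2UL^3}{N}\ll Y^{2-\epsilon}L^3.\]
For $j\ne 0$ we put $s=d_2d_2'|j|$. Then
\[d_1^2s=v|n-n'|\le vN\ll Y^{1-\epsilon},\qquad\text{and so}\qquad \frac{M}{v}\ll\frac{Y}{d_1^2s}.\]
Given $d_1$ and $s$, there are $O(\tau(s)^2)$ choices of $(d_2,d_2',j)$, and then $O(N)$ choices of $(n,n')$. By Lemma \ref{lmm:Quadratic} these terms contribute
\[\ll UMN\cdot\frac{YL^{O(1)}}{UW^{1/32}}\ll\frac{Y^2L^{O(1)}}{W^{1/32}}.\]
Since $W^{1/64}=\mathcal{Q}(\theta)^\delta$, the lemma follows.
\end{proof}

\begin{lmm}[Sums over primes]\label{lmm:Primes}
We have $S_{\mathbf{1}_{\mathbb{P}}}(\theta)\ll YL^{O(1)}\mathcal{Q}(\theta)^{-\delta}$.
\end{lmm}
\begin{proof}
Proper prime powers contribute $O(Y^{2/3})$ by the divisor bound, so by partial summation it is enough to bound $S_\Lambda(\theta)$. With $V=Y^{1/3}$, Vaughan's identity states that on $(X,Y]$ we have
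\[\Lambda=\mu_{\le V}*\log-(\mu_{\le V}*\Lambda_{\le V})*1+\mu_{>V}*(\Lambda_{>V}*1),\]
where the subscripts restrict the support. The sequences in brackets are bounded by $L$. Lemma \ref{lmm:TypeII} applies to the third term. It also applies to the part of the second term in which the first variable lies in $(V,V^2]$, since the other variable then exceeds $X/V^2=Y^{1/3}/q^3$.

In what remains, a variable $m\le V$ is convolved with $1$ or with $\log$, and the logarithm can be removed by partial summation. For given $m$ and $d$ the sum is then empty or a geometric series with ratio $e(md\theta)$. The total is
\[\ll L\sum_{m\le V}\sum_{d\le D}\min\Bigl(\frac{Y}{md},\frac{1}{\|md\theta\|}\Bigr),\]
and Lemma \ref{lmm:Linear} with $T=Y^{5/6}$ completes the proof.
\end{proof}

\section{Fourier analysis}\label{sec:Fourier}
For $0\le i<k$ let $\mathcal{I}_i\subseteq\{0,\dots,q-1\}$ be a set of consecutive integers and let $\mathcal{D}_i\subseteq\mathcal{I}_i$. We assume that
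\begin{equation}\label{eq:Digits}
\#\mathcal{I}_i\ge q/2,\qquad \#\mathcal{D}_i\ge(1-\eta)\#\mathcal{I}_i,
\end{equation}
and we put
\[\mathcal{B}=\Bigl\{\sum_{i=0}^{k-1}x_iq^i:x_i\in\mathcal{D}_i\Bigr\}.\]
All estimates will be uniform in these sets. We identify an integer $x\in[0,X)$ with its string of digits $x_i$. Let $\mathbf{P}$ be the probability measure under which the $x_i$ are independent and $x_i$ is uniform on $\mathcal{I}_i$. Let $\mathbf{E}$ be the corresponding expectation, and put $\rho=\mathbf{P}(\mathcal{B})$.

Set $J=\lceil 4\log{L}/\log{2}\rceil$ and $J_t=2^tJ$. We divide the positions $0\le i<k$ into the groups
\[\mathcal{S}_0=\{i:\min(i,k-1-i)<J_0\},\qquad \mathcal{S}_t=\{i:J_{t-1}\le\min(i,k-1-i)<J_t\}.\]
Sums and products over $t$ run over the $O(\log{L})$ non-empty groups. Let $Z_t(x)$ be the number of $i\in\mathcal{S}_t$ with $x_i\notin\mathcal{D}_i$, and let $\rho_t=\mathbf{P}(Z_t=0)$, so that $\rho=\prod_t\rho_t$. With $v_t=2\lceil\kappa J_t\rceil$ we define
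\[U_t=\sum_{j=0}^{v_t}(-1)^j\binom{Z_t}{j},\qquad \Delta_t=\binom{Z_t}{v_t},\qquad U=\prod_tU_t,\qquad \Delta=\sum_t\Delta_t\prod_{s\ne t}U_s.\]

\begin{lmm}[Sieve for the digits]\label{lmm:DigitSieve}
For each $t$ we have
\begin{equation}\label{eq:Bonferroni}
0\le U_t-\mathbf{1}_{Z_t=0}\le\Delta_t,\qquad \mathbf{E}\Delta_t\le 2^{-J_t}\rho_t.
\end{equation}
Moreover $U-\Delta\le\mathbf{1}_{\mathcal{B}}\le U$ and $\mathbf{E}\Delta\ll\rho L^{-4}$.
\end{lmm}
\begin{proof}
If $Z_t=0$ then $U_t=1$. Otherwise $U_t=\binom{Z_t-1}{v_t}$, because $v_t$ is even. This proves the first part of \eqref{eq:Bonferroni}. Since $\#\mathcal{S}_t\le 2J_t$ and $\eta^\kappa=1/4$, the second part follows from
\[\mathbf{E}\Delta_t\le 2^{\#\mathcal{S}_t}\eta^{v_t}\le 4^{-J_t},\qquad \rho_t\ge(1-\eta)^{2J_t}\ge 2^{-J_t}.\]
Replacing the factors $U_t$ of $U$ by $\mathbf{1}_{Z_t=0}$ one at a time shows that $0\le U-\mathbf{1}_{\mathcal{B}}\le\Delta$. By independence,
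\[\mathbf{E}\Delta\le\rho\sum_t2^{-J_t}\prod_s(1+2^{-J_s})\ll\rho 2^{-J}\le\rho L^{-4}.\qedhere\]
\end{proof}

A \emph{sieve measure} is a measure $(\prod_tP_t)\mathbf{P}$ in which each $P_t$ is either $U_t$ or $\Delta_t$. It is a product of non-negative measures $\mu_t$ on the digit strings indexed by $\mathcal{S}_t$. To \emph{flatten} the factor $\mu_t$ is to replace it by the uniform measure on $\{0,\dots,q-1\}^{\mathcal{S}_t}$ of the same mass. We call $\mu$ \emph{admissible} if it arises from a sieve measure by flattening some of the factors, possibly none.

For admissible $\mu$ we have $\hat{\mu}=\prod_t\hat{\mu}_t$, where $\hat{\mu}_t(\theta)$ is the integral of $e(\theta\sum_{i\in\mathcal{S}_t}x_iq^i)$ against $\mu_t$. By \eqref{eq:Bonferroni},
\begin{equation}\label{eq:Mass}
|\hat{\mu}_t(\theta)|\le\hat{\mu}_t(0)\le(1+2^{-J_t})\rho_t.
\end{equation}
The average of $e(n\theta)$ over at least $q/2$ consecutive integers has modulus at most
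\[F(\theta)=\min\Bigl(1,\frac{1}{q\|\theta\|}\Bigr).\]
Also $\binom{Z_t}{j}$ is the sum of $\prod_{i\in S}\mathbf{1}_{x_i\notin\mathcal{D}_i}$ over the subsets $S\subseteq\mathcal{S}_t$ of size $j$. Estimating the positions in $S$ trivially, we obtain
\begin{equation}\label{eq:Expansion}
|\hat{\mu}_t(\theta)|\le 2\sum_{\substack{S\subseteq\mathcal{S}_t\\ \#S\le v_t}}\ \prod_{i\in\mathcal{S}_t\setminus S}F(q^i\theta).
\end{equation}
For a flattened factor this follows from \eqref{eq:Mass}, using only the term $S=\emptyset$.

The next three lemmas adapt the $L^1$, hybrid and $L^\infty$ bounds of \cite[Section 5]{MayLarge} to admissible measures. Let $F^*(\theta)=\sup_{|\beta|\le 1/q}F(\theta+\beta)$.

\begin{lmm}[$L^1$ bound]\label{lmm:L1}
Let $S\subseteq\{0,\dots,j-1\}$, and put $\Psi_S(\theta)=\prod_{0\le i<j,\,i\notin S}F^*(q^i\theta)$. Then for every $\theta$ we have
\[\sum_{0\le b<q^j}\Psi_S\Bigl(\theta+\frac{b}{q^j}\Bigr)\le q^{\#S}(10\log{q})^j.\]
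The same bound holds for $q^j\int_0^1\Psi_S(\theta)d\theta$.
\end{lmm}
\begin{proof}
At most five of the points $\theta+b/q$ with $0\le b<q$ lie within $2/q$ of an integer. At any other point $\alpha$ we have $F^*(\alpha)\le 2/(q\|\alpha\|)$. Hence
\[\sum_{0\le b<q}F^*(\theta+b/q)\le 5+4\log{q}\le 10\log{q}.\]
In the sum of the lemma write $b=b'+b''q^{j-1}$, with $b'<q^{j-1}$ and $b''<q$. Only the factor with $i=0$ depends on $b''$. Summing over $b''$ costs $q$ if $0\in S$, and at most $10\log{q}$ otherwise. What is left is a sum of the same form with $j-1$ and $q\theta$ in place of $j$ and $\theta$, so the first claim follows by induction. The second follows on integrating over $\theta$.
\end{proof}

\begin{lmm}[Hybrid estimate]\label{lmm:Hybrid}
If $\mu$ is admissible and $Q\ge q^J$, then
\[\int_{\mathfrak{M}(Q)}|\hat{\mu}(\theta)|d\theta\ll\frac{\rho Q^{\delta/2}}{X}.\]
\end{lmm}
\begin{proof}
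Let $t$ be the least integer with $q^{J_t}\ge 2Q^2$, and put $j=J_t$. Then $t\ge 1$, and so $q^j<4Q^4$. The groups $\mathcal{S}_s$ with $s\le t$ make up the set $\mathcal{T}=\{i:\min(i,k-1-i)<j\}$, which has at most $2j$ elements.

For $s>t$ we use \eqref{eq:Mass}. These factors contribute $\ll\rho(1-\eta)^{-2j}\le 2^j\rho$. For $s\le t$ we use \eqref{eq:Expansion}, noting that $2^{t+1}\le 2^j$ and $\sum_{s\le t}v_s\le 5\kappa j$ because $J$ is large. As $\mathcal{T}$ has at most $4^j$ subsets, we find that
\begin{equation}\label{eq:HybridSplit}
\int_{\mathfrak{M}(Q)}|\hat{\mu}(\theta)|d\theta\ll 16^j\rho\max_{\substack{S\subseteq\mathcal{T}\\ \#S\le 5\kappa j}}I(S),\qquad I(S)=\int_{\mathfrak{M}(Q)}\prod_{i\in\mathcal{T}\setminus S}F(q^i\theta)d\theta.
\end{equation}
We claim that $I(S)\le q^{\#S}(10\log{q})^{2j}/X$. If $2j>k$ then $\mathcal{T}$ contains every position, and the claim follows from Lemma \ref{lmm:L1} with $k$ in place of $j$.

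Suppose that $2j\le k$. Let $S'=S\cap[0,j)$ and $S''=\{i-(k-j):i\in S,\ i\ge k-j\}$. To each fraction $\ell/r$ in \eqref{eq:Arc} assign a nearest point $b/q^j$. The fractions are $Q^{-2}$-separated modulo $1$, so they receive distinct $b$ modulo $q^j$. On the arc about $\ell/r$ we have $|\theta-b/q^j|\le Q/X+q^{-j}/2\le q^{-j}$, and therefore
\[\prod_{i\in\mathcal{T}\setminus S}F(q^i\theta)\le\Psi_{S'}(b/q^j)\Psi_{S''}(q^{k-j}\theta).\]
The last factor has period $q^{j-k}$, which is at least the length $2Q/X$ of the arc. By Lemma \ref{lmm:L1}, its integral over the arc is at most $q^{\#S''}(10\log{q})^j/X$. Summing over $b$ by Lemma \ref{lmm:L1} proves the claim.

Since $q\ge q_0$ we have $16(10\log{q})^2\le q^\kappa$. Thus \eqref{eq:HybridSplit} is $\ll\rho q^{6\kappa j}/X\ll\rho Q^{24\kappa}/X$, and $24\kappa=\delta/2$.
\end{proof}

\begin{lmm}[$L^\infty$ bound]\label{lmm:LInf}
Let $\mu$ be admissible and $2\le Q\le X^{1/5}$. Let $\theta$ be as in \eqref{eq:Arc}, where $r$ has a prime factor which does not divide $q$. Then
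\[\hat{\mu}(\theta)\ll\rho\exp\Bigl(-\frac{c_qk}{\log{Q}}\Bigr),\]
with $c_q>0$ depending only on $q$.
\end{lmm}
\begin{proof}
The number $q^i\ell/r$ is never an integer, so for $i\le k/2$ we have $\|q^i\theta\|\ge 1/Q-Q/X^{1/2}\ge 1/(2Q)$. If $\|\alpha\|\le 1/(2q)$ then $\|q\alpha\|=q\|\alpha\|$. It follows that, whenever $q^j>Q$, any $j$ consecutive positions $i\le k/2$ include one with $\|q^i\theta\|>1/(2q)$.

Choose $t$ with $k/8<J_t\le k/4$. Then $\mathcal{S}_t$ contains $[J_t/2,J_t)$, and so contains at least $c_q'k/\log{Q}-1$ positions of this kind, for some $c_q'>0$. At such a position, the average of $e(nq^i\theta)$ over any set of digits containing two consecutive integers has modulus at most
\[1-\frac{2-|1+e(q^i\theta)|}{q}\le 1-\frac{2-2\cos(\pi/2q)}{q}<1.\]
This applies to the full set of digits, and by \eqref{eq:Digits} it applies to $\mathcal{D}_i$.

By \eqref{eq:Bonferroni}, the factor $\mu_t$ is flat, or has mass at most $2^{-J_t}\rho_t$, or differs by a measure of at most this mass from $\rho_t$ times the uniform probability measure on $\prod_{i\in\mathcal{S}_t}\mathcal{D}_i$. In each case $\hat{\mu}_t(\theta)\ll\rho_t\exp(-c_qk/\log{Q})$. We bound the other factors by \eqref{eq:Mass}.
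\end{proof}

\section{Minor arcs}
In this section and the next, $C\ge 0$ is a fixed constant and $G$ is a function on the integers in $[0,X)$ such that
\begin{equation}\label{eq:Hypothesis}
|\hat{G}(\theta)|\le XL^C\mathcal{Q}(\theta)^{-\delta}\qquad\text{for all $\theta$.}
\end{equation}
Our major arcs are $\mathfrak{M}(Q_0)$, where
\[Q_0=q^JL^{2(C+4)/\delta}.\]
Since $q$ is fixed, we have $Q_0=L^{O(1)}$.

\begin{lmm}\label{lmm:Minor}
If $\mu$ is admissible, then
\[\int_{\theta\notin\mathfrak{M}(Q_0)}|\hat{G}(\theta)\hat{\mu}(\theta)|d\theta\ll\frac{\rho}{L^4}.\]
\end{lmm}
\begin{proof}
For $Q\ge Q_0$, the set where $Q<\mathcal{Q}(\theta)\le 2Q$ contributes $\ll XL^CQ^{-\delta}\cdot\rho Q^{\delta/2}/X$, by \eqref{eq:Hypothesis} and Lemma \ref{lmm:Hybrid}. Summing over $Q=2^iQ_0$ gives $O(\rho L^CQ_0^{-\delta/2})$, as required.
\end{proof}

\section{Major arcs}
Let $T$ be the least integer with $2^{J_T}\ge Q_0^{10}$, and put $K=J_T$. Then $K\ll\log{L}$. We refer to the first $K$ and the last $K$ digits of $x$ as its \emph{outer digits}. For a sieve measure $\mu$, let $\mu^\flat$ be obtained by flattening every factor with $t>T$. The outer digits have the same distribution under $\mu$ as under $\mu^\flat$.

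\begin{lmm}\label{lmm:Major}
If $\mu$ is a sieve measure, then
\[\int_{\mathfrak{M}(Q_0)}|\hat{G}(\theta)|\,|\hat{\mu}(\theta)-\widehat{\mu^\flat}(\theta)|d\theta\ll\frac{\rho}{L^4}.\]
\end{lmm}
\begin{proof}
The set $\mathfrak{M}(Q_0)$ has measure $O(Q_0^3/X)$, and $|\hat{G}|\le XL^C$. It is therefore enough to show that $\hat{\mu}(\theta)-\widehat{\mu^\flat}(\theta)\ll\rho Q_0^{-9}$ for $\theta$ as in \eqref{eq:Arc} with $Q=Q_0$.

If $r$ has a prime factor not dividing $q$, then Lemma \ref{lmm:LInf} gives this bound for each term separately, since $k\asymp L$ and $\log{Q_0}\ll\log{L}$. Otherwise $r\mid q^K$, because $r\le 2^K$. The number $x'=\sum_{K\le i<k-K}x_iq^i$ is a multiple of $q^K$ and is less than $X/q^K$, so
\[e(x'\theta)=e(x'\beta)=1+O(Q_0/q^K)=1+O(Q_0^{-9}).\]
Thus $e(x\theta)$ is a function of the outer digits up to an error $O(Q_0^{-9})$. Both measures have mass $O(\rho)$ by \eqref{eq:Mass}, and the bound follows.
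\end{proof}

Let $G^\flat(x)$ be the mean of $G$ over the integers in $[0,X)$ with the same outer digits as $x$. These integers form an arithmetic progression with common difference $q^K$ and $q^{k-2K}$ terms.

\begin{prpstn}[Transference]\label{prpstn:Transfer}
Suppose that $G$ is non-negative and satisfies \eqref{eq:Hypothesis}, and that $G^\flat(x)\ll L$ for all $x$. Then
\[\frac{1}{\#\mathcal{B}}\sum_{x\in\mathcal{B}}G(x)=\frac{1}{\#\mathcal{B}}\sum_{x\in\mathcal{B}}G^\flat(x)+O\Bigl(\frac{1}{L^3}\Bigr).\]
\end{prpstn}
\begin{proof}
For a sieve measure $\mu$ we have $\sum_xG^\flat(x)\mu(x)=\sum_xG(x)\mu^\flat(x)$. Parseval's identity and Lemmas \ref{lmm:Minor} and \ref{lmm:Major} therefore give
\[\sum_x\bigl(G(x)-G^\flat(x)\bigr)\mu(x)=\int_0^1\overline{\hat{G}(\theta)}\bigl(\hat{\mu}(\theta)-\widehat{\mu^\flat}(\theta)\bigr)d\theta\ll\frac{\rho}{L^4}.\]
Now $U\mathbf{P}$ is a sieve measure, and $\Delta\mathbf{P}$ is a sum of $O(\log{L})$ sieve measures. Since $G$ and $G^\flat$ are non-negative, Lemma \ref{lmm:DigitSieve} shows that
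\begin{align*}
\bigl|\mathbf{E}[(G-G^\flat)\mathbf{1}_{\mathcal{B}}]\bigr|&\le\bigl|\mathbf{E}[(G-G^\flat)U]\bigr|+\mathbf{E}[G\Delta]+\mathbf{E}[G^\flat\Delta]\\
&\le 2\mathbf{E}[G^\flat\Delta]+O(\rho L^{-3})\ll\rho L^{-3}.
\end{align*}
Each point of $\mathcal{B}$ has probability $\rho/\#\mathcal{B}$, so the result follows on dividing by $\rho$.
\end{proof}

\section{Chen's minorant}\label{sec:Sieve}
Let $a$ be a non-zero even integer and let $\sigma\in\{1,-1\}$. Throughout this section $m$ stands for $\sigma(n-a)$. Let $u$ be an integer such that
\begin{equation}\label{eq:Setup}
(u(u-a),q)=1,\qquad n,m\in(X,Y]\ \text{ for all }n\in[u,u+qX).
\end{equation}
In particular $|a|\le 2Y$. Our estimates are uniform in $a$ and $u$. We put
\[P(w)=\prod_{\substack{p<w\\ p\nmid aq}}p,\qquad V(w)=\prod_{p\mid P(w)}\Bigl(1-\frac{1}{p-1}\Bigr).\]

We recall the linear sieve \cite[Theorem 11.12 and Section 12.1]{Opera}. The weight $\lambda_d^+(E,w)$ equals $(-1)^r$ if $d=p_1\cdots p_r$ divides $P(w)$, where $p_1>\dots>p_r$ and $p_1\cdots p_{j-1}p_j^3<E$ for all odd $j\le r$. It is zero otherwise. The weight $\lambda_d^-(E,w)$ is defined in the same way with even $j$. Then
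\[\sum_{d\mid n}\lambda_d^-(E,w)\le\mathbf{1}_{(n,P(w))=1}\le\sum_{d\mid n}\lambda_d^+(E,w).\]
Writing $s=\log{E}/\log{w}$, we have uniformly as $E\to\infty$
\begin{align}
\sum_d\frac{\lambda_d^+(E,w)}{\phi(d)}&\le V(w)\Bigl(\frac{2e^\gamma}{s}+o(1)\Bigr)&&(1\le s\le 3),\label{eq:Upper}\\
\sum_d\frac{\lambda_d^-(E,w)}{\phi(d)}&\ge V(w)\Bigl(\frac{2e^\gamma\log(s-1)}{s}+o(1)\Bigr)&&(2\le s\le 4).\label{eq:Lower}
\end{align}

For primes $z\le p_1<p_2$ with $y\le p_2\le(Y/p_1)^{1/2}$, let $\nu(p_1p_2)$ be $1$ if $p_1<y$ and $2$ if $p_1\ge y$. Let $\nu$ vanish elsewhere, and put $b=\nu*\mathbf{1}_{\mathbb{P}}$. Then $b$ is bounded and $\nu$ is supported on $[zy,Y^{2/3}]$. For $n\in[u,u+qX)$ we define
\begin{align*}
g_0(n)&=\mathbf{1}_{\mathbb{P}}(n)\sum_{d\mid m}\lambda_d^+(D,z),&
g_2(n)&=\mathbf{1}_{\mathbb{P}}(n)\sum_{\substack{z\le p<y\\ p\nmid a}}\sum_{pd\mid m}\lambda_d^+(D/p,z),\\
g_1(n)&=\mathbf{1}_{\mathbb{P}}(n)\sum_{d\mid m}\lambda_d^-(D,z),&
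g_3(n)&=b(m)\sum_{d\mid n}\lambda_d^+(D,D^{1/3}),
\end{align*}
and we let these functions vanish for other $n$. The functions $g_0$, $g_0-g_1$, $g_2$ and $g_3$ are non-negative. Chen's minorant is
\[g=g_1-\tfrac12g_2-\tfrac12g_3.\]

\begin{lmm}\label{lmm:Minorant}
Let $n\equiv u\Mod{q}$ and $g(n)>0$. Then $g(n)\le 1$, $n$ is prime, and $m$ has no prime factor below $z$. If $m$ is squarefree, then it has at most two prime factors.
\end{lmm}
\begin{proof}
We must have $g_1(n)>0$, so $n$ is prime, $(m,P(z))=1$ and $g(n)\le g_1(n)\le 1$. We have $(m,q)=1$ by \eqref{eq:Setup}, and a common prime factor of $m$ and $a$ would equal $n>y$. Hence $m$ has no prime factor below $z$, and $g_2(n)$ is the number of its prime factors below $y$. Also $g_3(n)=b(m)$.

Suppose that $m$ is squarefree with at least three prime factors. At most one of them is below $y$, because $g_2(n)<2$. Since $zy^3>Y$, it follows that $m=p_1p_2p_3$ with $p_1<p_2<p_3$ and $y\le p_2\le(Y/p_1)^{1/2}$. But then $g_2(n)+g_3(n)\ge\mathbf{1}_{p_1<y}+\nu(p_1p_2)=2$, a contradiction.
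\end{proof}

\begin{lmm}\label{lmm:MinorantFourier}
For $0\le j\le 3$ we have $\hat{g}_j(\theta)\ll YL^{O(1)}\mathcal{Q}(\theta)^{-\delta}$.
\end{lmm}
\begin{proof}
We first recall why the moduli factor (compare \cite[Lemma 12.16]{Opera}). Let $d=p_1\cdots p_r$ lie in the support of $\lambda^+(E,w)$, or of $\lambda^-(E,w)$ with $w^2\le E$. Then $p_1\cdots p_{i-1}p_i^2<E$ for every $i$. Given $R\in[1,E]$, we distribute $p_1,p_2,\dots$ in turn between two factors $d_1\le R$ and $d_2\le E/R$. There is always room for $p_i$ in one of them, as otherwise $p_1\cdots p_{i-1}p_i^2>E$.

This shows that the moduli in $g_0$, $g_1$ and $g_3$ are factorable. For a modulus $pd$ in $g_2$ and $R\in[y,D]$, we use the same argument with $E=D/p$ and with $R/p$ in place of $R$, and then put $p$ into the first factor. Moreover $pd$ determines $p$, since $p$ is its only prime factor of size at least $z$. In every case, then, the coefficients are bounded by $1$ and supported on factorable moduli coprime to $a$.

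The condition $d\mid m$ says that $n\equiv a\Mod{d}$, so Lemma \ref{lmm:Primes} deals with $g_0$, $g_1$ and $g_2$. For $g_3$ we sum over $m$ instead. The condition $d\mid n$ becomes $m\equiv-\sigma a\Mod{d}$, and $e(n\theta)=e(a\theta)e(\sigma m\theta)$. For $m>X$ both variables in the convolution $b=\nu*\mathbf{1}_{\mathbb{P}}$ are at least $Y^{1/3}/q^3$, so Lemma \ref{lmm:TypeII} applies.
\end{proof}

To find the mean of $g$ on a progression we need only classical distribution estimates.

\begin{lmm}\label{lmm:BV}
Let $f$ be $\mathbf{1}_{\mathbb{P}}$ or $b$, and let $\mathcal{H}\subseteq(X,Y]$ be an interval. Then for any $A>0$
\[\sum_{d\le Y^{1/2-\epsilon/2}}\max_{(r,d)=1}\Bigl|\sum_{\substack{n\in\mathcal{H}\\ n\equiv r\Mod{d}}}f(n)-\frac{1}{\phi(d)}\sum_{n\in\mathcal{H}}f(n)\Bigr|\ll_A\frac{Y}{L^A}.\]
\end{lmm}
\begin{proof}
For $\mathbf{1}_{\mathbb{P}}$ this is the Bombieri--Vinogradov theorem. For $b$ we use its bilinear form \cite[Theorem 17.4]{IK}, combined with the Siegel--Walfisz theorem. Let $\alpha$ be bounded and supported on $[1,M]$, and let $\beta$ be the indicator function of the primes in a subinterval of $[N,2N]$, where $M,N\ge Y^{1/10}$ and $MN\ll Y$. Then for any $A'>0$
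\[\sum_{d\le Y^{1/2-\epsilon/2}}\max_{(r,d)=1}\Bigl|\sum_{n\equiv r\Mod{d}}(\alpha*\beta)(n)-\frac{1}{\phi(d)}\sum_{(n,d)=1}(\alpha*\beta)(n)\Bigr|\ll_{A'}\frac{Y}{L^{A'}}.\]
Split both variables of $\nu*\mathbf{1}_{\mathbb{P}}$ into intervals whose endpoints have ratio $1+L^{-A-1}$. We apply this estimate, with $A'$ large, to each of the $O(L^{2A+4})$ boxes whose products all lie in $\mathcal{H}$. The other boxes which meet $\mathcal{H}$ involve only integers within $O(YL^{-A-1})$ of an endpoint of $\mathcal{H}$. Since $b$ is bounded, they contribute $\ll\sum_d(YL^{-A-1}/\phi(d)+1)\ll YL^{-A}$. Finally, all the integers counted have no prime factor below $z$, so dropping the condition $(n,d)=1$ costs $\ll\sum_dY/(z\phi(d))\ll YL/z$.
\end{proof}

\begin{lmm}\label{lmm:Progression}
The constant $\epsilon$ can be chosen so that the following holds. Let $\mathcal{P}\subseteq[u,u+qX)$ be an arithmetic progression of integers congruent to $u$ modulo $q$. Suppose that its common difference $q^j$, with $j\ge 1$, is at most $L^{O(1)}$, and that $\#\mathcal{P}\ge XL^{-O(1)}$. Then
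\[\sum_{n\in\mathcal{P}}g(n)\gg\frac{\#\mathcal{P}}{L^2}.\]
\end{lmm}
\begin{proof}
This is Chen's calculation, with the parameters of \cite[Chapter 10]{Nathanson}. Put $\xi=1/2-\epsilon$ and $H=q^j\#\mathcal{P}$. By the prime number theorem with its classical error term, a subinterval of $(X,Y]$ of length $(1+o(1))H$ contains $(1+o(1))H/L$ primes. In the same way, the sum of $b$ over such an interval is
\[(1+o(1))\sum_t\frac{\nu(t)H}{t\log(Y/t)}=(B(\epsilon)+o(1))\frac{H}{L},\]
where
\[B(\epsilon)=\iint_{\substack{1/8\le s\le t\le(1-s)/2\\ t\ge 1/3-\epsilon}}\frac{1+\mathbf{1}_{s\ge 1/3-\epsilon}}{st(1-s-t)}\,ds\,dt.\]

Let $(d,aq)=1$. By \eqref{eq:Setup}, the conditions $n\in\mathcal{P}$ and $d\mid m$ place $n$ in such an interval and in a reduced class modulo $q^jd$. The conditions $n\in\mathcal{P}$ and $d\mid n$ do the same for $m$. Lemma \ref{lmm:BV} lets us replace each of the resulting sums by its main term, with total error $O_A(YL^{-A})$.

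Since $aq$ has $O(1)$ prime factors of size at least $z$, Mertens' theorem gives $V(D^{1/3})=(3/(8\xi)+o(1))V(z)$. Also $V(z)\gg 1/L$, as $a$ is even. Put $Z=e^\gamma V(z)H/(\phi(q^j)L)$, so that $Z\gg\#\mathcal{P}/L^2$. From \eqref{eq:Upper} and \eqref{eq:Lower} we obtain
\begin{align*}
\sum_{n\in\mathcal{P}}g_1(n)&\ge Z\Bigl(\frac{\log(8\xi-1)}{4\xi}+o(1)\Bigr),\\
\sum_{n\in\mathcal{P}}g_2(n)&\le Z\Bigl(\int_{1/8}^{1/3-\epsilon}\frac{dt}{4t(\xi-t)}+o(1)\Bigr),\\
\sum_{n\in\mathcal{P}}g_3(n)&\le Z\Bigl(\frac{B(\epsilon)}{4\xi}+o(1)\Bigr).
\end{align*}
The values of $s$ used here are $8\xi$, then $8(\xi-t)\in[4/3,3]$ for $p=Y^t$, and then $3$. Thus $\sum_{n\in\mathcal{P}}g(n)\ge(\Phi(\epsilon)+o(1))Z$, where
\[\Phi(\epsilon)=\frac{\log(8\xi-1)}{4\xi}-\int_{1/8}^{1/3-\epsilon}\frac{dt}{8t(\xi-t)}-\frac{B(\epsilon)}{8\xi}.\]
This function is continuous at $\epsilon=0$. We have $4\Phi(0)=\log(3/2)-B(0)$, where $\log(3/2)=0.405\ldots$ and
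\[B(0)=\int_{1/8}^{1/3}\frac{\log(2-3s)}{s(1-s)}ds=0.363\ldots.\]
We fix $\epsilon\in(0,1/100)$ with $\Phi(\epsilon)>0$.
\end{proof}

\section{Proof of Theorems \ref{thrm:Goldbach}, \ref{thrm:Twin} and \ref{thrm:Many}}
All three theorems come from the following statement about product sets.

\begin{prpstn}\label{prpstn:Chen}
Let $\mathcal{B}$ be defined by digit sets satisfying \eqref{eq:Digits}. Let $a$ be a non-zero even integer, let $\sigma\in\{1,-1\}$, and let $u$ satisfy \eqref{eq:Setup}. Then there are $\gg\#\mathcal{B}/L^2$ primes $p\in u+q\mathcal{B}$ such that $\sigma(p-a)$ is a product of at most two primes, each of size at least $z$.
\end{prpstn}
\begin{proof}
Let $f$ be one of the non-negative functions $g_0$, $g_0-g_1$, $g_2$, $g_3$, and put $G(x)=f(u+qx)$ for $0\le x<X$. With $\theta_h=(\theta+h)/q$ we have
\[\hat{G}(\theta)=\frac{1}{q}\sum_{0\le h<q}e(-u\theta_h)\hat{f}(\theta_h),\qquad \mathcal{Q}(\theta)\le q\mathcal{Q}(\theta_h).\]
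By Lemma \ref{lmm:MinorantFourier}, all four functions $G$ satisfy \eqref{eq:Hypothesis} with a common constant $C$.

Each value $G^\flat(x)$ is the mean of $f$ over a progression $\mathcal{P}$ with common difference $q^{K+1}$ and $q^{k-2K}$ terms, and this progression satisfies the hypotheses of Lemma \ref{lmm:Progression}. We have $f(n)\ll\tau(n)+\tau(m)$, and on $\mathcal{P}$ both $n$ and $m$ are coprime to $q$. Therefore
\[\sum_{n\in\mathcal{P}}f(n)\ll\sum_{d\le Y^{1/2}}\Bigl(\frac{\#\mathcal{P}}{d}+1\Bigr)\ll L\#\mathcal{P},\]
so that $G^\flat\ll L$. Proposition \ref{prpstn:Transfer} now applies to each of the four functions. Since $g$ is a linear combination of them, Lemma \ref{lmm:Progression} gives
\[\frac{1}{\#\mathcal{B}}\sum_{x\in\mathcal{B}}g(u+qx)\ge\min_{\mathcal{P}}\frac{1}{\#\mathcal{P}}\sum_{n\in\mathcal{P}}g(n)-O\Bigl(\frac{1}{L^3}\Bigr)\gg\frac{1}{L^2}.\]
Only $O(Y^{7/8})$ integers $m\le Y$ are divisible by the square of a prime $p\ge z$, whereas $\#\mathcal{B}\ge(q/3)^k\ge X^{9/10}$. The result follows from Lemma \ref{lmm:Minorant}.
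\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Many}]
We take $c=\eta/4$.

For (1), choose $k$ with $q^{k+2}\le x<q^{k+3}$. Let each $\mathcal{I}_i$ be the full set of digits and each $\mathcal{D}_i$ the set of permitted digits. Take $a=-2$, $\sigma=1$ and $u=r+vq^{k+1}$, where $v$ is a non-zero permitted digit. Then \eqref{eq:Digits} and \eqref{eq:Setup} hold. Every $n\in u+q\mathcal{B}$ satisfies $n\le x$ and $n,n+2\in\mathcal{A}$. Since $\#\mathcal{B}=(q-\#\mathcal{E})^k\gg\#(\mathcal{A}\cap[1,x])$, Proposition \ref{prpstn:Chen} gives \eqref{eq:Twin}.

For (2), write $N=\sum_{i=0}^{k+2}N_iq^i$ in base $q$, with $N_{k+2}\ne 0$. We will choose carries $e_i\in\{0,1\}$ with $e_0=e_{k+3}=0$, and put
\[T_i=N_i-e_i+qe_{i+1}.\]
If digits $n_i,m_i$ satisfy $n_i+m_i=T_i$ for $0\le i\le k+2$, then $n=\sum_in_iq^i$ and $m=\sum_im_iq^i$ have sum $N$.

By hypothesis there are permitted digits $n_0,m_0$, coprime to $q$, with $n_0+m_0\equiv N\Mod{q}$. We fix them, and this determines $e_1$. For $i=1,\dots,k+1$ in turn we choose $e_{i+1}$ so that $q/2-1\le T_i<3q/2-1$, which is possible since $-1\le N_i-e_i\le q-1$. The digits $n_i$ for which $T_i-n_i$ is also a digit then form an interval with
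\[\min(T_i+1,2q-1-T_i)\ge q/2\]
elements. Requiring $n_i$ and $T_i-n_i$ to be permitted removes at most $2cq$ of these, which is a proportion at most $\eta$. For $1\le i\le k$ we call this interval $\mathcal{I}_{i-1}$ and the remaining set $\mathcal{D}_{i-1}$, so that \eqref{eq:Digits} holds. At position $k+1$ we fix one of the remaining choices with $n_{k+1},m_{k+1}\ge 2$. Lastly $0\le T_{k+2}\le q-1$, so by hypothesis we can fix $n_{k+2}$ and $m_{k+2}$, each zero or permitted, with sum $T_{k+2}$.

Take $a=N$, $\sigma=-1$ and $u=n_0+n_{k+1}q^{k+1}+n_{k+2}q^{k+2}$. A zero at position $k+2$ is a leading zero, so $n$ and $N-n$ lie in $\mathcal{A}$ for every $n\in u+q\mathcal{B}$. We have $u\ge 2qX$, $N-u\ge 2qX$ and $N<Y$, and hence \eqref{eq:Setup} holds. By Proposition \ref{prpstn:Chen} the number of representations is
\[\gg\frac{(q/3)^k}{L^2}\gg\frac{N^{1-\log{3}/\log{q}}}{(\log{N})^2},\]
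and so it exceeds $N^{1-2/\log{q}}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thrm:Goldbach} and \ref{thrm:Twin}]
We may assume that $q_0\ge 1/c$. For even $a$, the number of residues $r$ modulo $q$ with $(r(r-a),q)=1$ is at least
\[\frac{q}{2}\prod_{p\mid q,\ p>2}\Bigl(1-\frac{2}{p}\Bigr)\gg\frac{q}{(\log\log{q})^2},\]
with an absolute implied constant. For $q\ge q_0$ we can therefore avoid any four given residues, and the coprimality hypotheses of Theorem \ref{thrm:Many} hold when $\mathcal{E}=\{a_0\}$. This proves Theorem \ref{thrm:Twin}.

If $a_0\ne 1$, then a digit $t$ can be written as $t+0$ unless $t=a_0\ge 2$, in which case we write it as $1+(a_0-1)$. Thus Theorem \ref{thrm:Many}(2) gives the first part of Theorem \ref{thrm:Goldbach}.

If $a_0=1$, choose $k$ with $q^{k+2}\le N<q^{k+3}$ and a digit $r\ne 1$ with $(r(N-r),q)=1$. We apply Proposition \ref{prpstn:Chen} with $a=N$, $\sigma=-1$ and $u=r+2q^{k+1}$, taking each $\mathcal{I}_i$ to be the full set of digits and each $\mathcal{D}_i$ to be the set of permitted digits. Since $u+q\mathcal{B}\subseteq\mathcal{A}$, this gives the second part.
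\end{proof}

\end{document}
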